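# The lemon law for random Lindblad operators and the circular law for random quantum channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_1,\dots,G_r$ be independent $N\times N$ Ginibre matrices and let $\mathcal L$ be the Lindblad operator with these jump operators. Suppose that $r\to\infty$ with $N$, at any rate. We prove that the eigenvalue distribution of $\mathcal L$, centered and rescaled, converges to the Brown measure of a free circular Brownian motion with an explicit initial condition. When there is no Hamiltonian, the initial condition is self-adjoint and the limit is the *lemon law* predicted by Denisov, Laptyeva, Tarnowski, Chruściński and Życzkowski.

Let $\Phi$ be the quantum channel defined by a Haar isometry from $\mathbb C^N$ to $\mathbb C^r\otimes\mathbb C^N$. Under the same assumption, we prove that the eigenvalues of $\sqrt r\,\Phi$ obey the circular law and that the second eigenvalue of $\Phi$ has modulus $(1+o(1))/\sqrt r$. This confirms the prediction of Bruzda, Cappellini, Sommers and Życzkowski. For every sufficiently large fixed $r$, the eigenvalue distributions of both models converge to the Brown measures of their free limits.

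The main step is a bound on small singular values that is uniform in $N$ and $r$. It comes from a finite-$N$ inequality modeled on the Hamilton–Jacobi equation for the regularized log determinant.

## 1 Introduction

Ginibre [15] showed that the eigenvalues of a large matrix with independent complex Gaussian entries fill a disk uniformly. In free probability, this limit is the Brown measure [5] of a circular element $c$. Ho and Zhong [20] computed the Brown measure of $x_0+c_t$, where $c_t$ is a free circular Brownian motion and $x_0$ is self-adjoint. Following Driver, Hall and Kemp [14], they showed that the regularized log determinant solves the Hamilton–Jacobi equation
$$\frac{\partial S}{\partial t}=\varepsilon\Big(\frac{\partial S}{\partial\varepsilon}\Big)^2,\tag{1.1}$$
and they followed its characteristics down to $\varepsilon=0$.

Convergence of $*$-moments does not force eigenvalues to converge to the Brown measure. One must also control the small singular values. This has been done for Ginibre perturbations by Śniady [28], for quadratic polynomials in Ginibre matrices by Cook, Guionnet and Husson [12], and recently for arbitrary polynomials in GUE matrices by Collins, Kitagawa, Miyagawa, Yuan and Zhong [11].

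In this article we treat the two standard random models of open quantum systems. Both are *superoperators*, that is, linear maps on $M_N(\mathbb C)$. They have $N^4$ entries built from $rN^2$ Gaussian variables through tensor products, and the results above do not apply to them. Throughout, $G_1,\dots,G_r$ are independent $N\times N$ matrices with i.i.d. centered complex Gaussian entries of variance $1/N$. Convergence of eigenvalue distributions means weak convergence in probability as $N\to\infty$.

### 1.1 Lindblad Case

Write $\mathcal D[G](v)=GvG^*-\frac12(G^*Gv+vG^*G)$. Let $H=H_N$ be deterministic Hermitian matrices of bounded norm that converge in distribution to $h$. We consider
$$\mathcal L(v)=-i[H,v]+\frac1{\sqrt r}\sum_{j=1}^r\mathcal D[G_j](v).$$
Denisov et al. [13] studied the variant with a normalized square Wishart matrix as Kossakowski matrix. With $G_j^\circ$ the traceless part of $G_j$, it is
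$$\mathcal L_W=\frac{N}{\sum_j\operatorname{Tr}G_j^{\circ*}G_j^\circ}\sum_{j=1}^{N^2-1}\mathcal D[G_j^\circ].$$
They found numerically that the spectrum has the shape of a lemon. They computed its boundary by replacing the jump term with an independent real Ginibre matrix. Related heuristic and numerical results appear in [8, 27, 29]. To our knowledge, convergence of the eigenvalue distribution had not been proved for any of these models.

**Theorem 1.1.** *The following statements hold.*

1. *If $r=r_N\to\infty$, the eigenvalue distribution of $\mathcal L+\sqrt r$ converges to the Brown measure of $x_0+c$. Here*
$$x_0=d\otimes1+1\otimes\bar d,\qquad d=-ih-\tfrac12s,$$
*$s$ is a standard semicircular element free from $h$, and $c$ is a standard circular element $*$-free from $x_0$.*

2. *If $H=0$, the limit is the following lemon law. Let $\mu$ be the law of the average of two classically independent standard semicircular variables, and put*
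$$\ell(a)=\inf\Big\{b>0:\int\frac{d\mu(x)}{(a-x)^2+b^2}\le1\Big\}.$$
*The lemon law is carried by $\{a+ib:|a|<2,\ |b|<\ell(a)\}$, where it has the density*
$$\frac1\pi\Big(1-\frac12\frac{d}{da}\int\frac{x\,d\mu(x)}{(a-x)^2+\ell(a)^2}\Big).\tag{1.2}$$

3. *The eigenvalue distribution of $N(\mathcal L_W+1)$ converges to the lemon law.*

4. *There is $r_0$, depending only on $\sup_N\|H_N\|$, such that for each fixed $r\ge r_0$ the eigenvalue distribution of $\mathcal L$ converges to the Brown measure of its limit in $*$-distribution.*

### 1.2 Channel Case

Let $V:\mathbb C^N\to\mathbb C^r\otimes\mathbb C^N$ be a Haar isometry with $N\times N$ blocks $V_1,\dots,V_r$. The associated channel is
$$\Phi(v)=\sum_{j=1}^rV_jvV_j^*.$$
For $r=N^2$, its law is the uniform measure on the convex body of all channels [21]. One eigenvalue of $\Phi$ equals $1$. We write $|\lambda_2|$ for the largest modulus among the others.

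Bruzda et al. [6, 7] predicted that these other eigenvalues fill the disk of radius $r^{-1/2}$ uniformly. The rigorous results we know of concern singular values [1, 21], self-adjoint channels [22], and upper bounds of order $r^{-1/2}$ on $|\lambda_2|$ [16, 23, 25].

**Theorem 1.2.** *The following statements hold.*

1. *If $r=r_N\to\infty$, the eigenvalue distribution of $\sqrt r\,\Phi$ converges to the uniform measure on the unit disk.*
2. *If $r=r_N\to\infty$, then $\sqrt r\,|\lambda_2|\to1$ in probability.*
3. *There is an absolute constant $r_0$ such that for each fixed $r\ge r_0$ the eigenvalue distribution of $\Phi$ converges to the Brown measure of its limit in $*$-distribution.*

We do not compute $r_0$, and our argument leaves fixed $r<r_0$ open.

Equation (1.1) enters twice. Its solution identifies the limits. Its quadratic term also suggests how to bound small singular values, since many of them would make the regularized log determinant grow very fast under Brownian noise.

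Section 2 collects the background and puts both models in one form. Section 3 proves the bound on small singular values, and Section 4 derives the limit laws. The operator $\mathcal L_W$ is treated in the Appendix.

## 2 Preliminaries

### 2.1 The Brown Measure

For $x$ in a tracial $W^*$-probability space $(\mathscr A,\tau)$, set
$$S_x(z,\varepsilon)=\tau\log(|x-z|^2+\varepsilon),\qquad S_x(z,0)=\lim_{\varepsilon\downarrow0}S_x(z,\varepsilon).$$
The Brown measure of $x$ is $\frac1{4\pi}\Delta_zS_x(z,0)$. For a matrix it is the eigenvalue distribution.

**Lemma 2.1.** *Let $Y_N$ be random square matrices with $\|Y_N\|\le C$ on events $\mathcal E$ of probability tending to one. Suppose that for every $z$ the singular value distribution $\nu_{N,z}$ of $Y_N-z$ converges weakly in probability to the law of $|x-z|$. Suppose also that $\mathbb E[1_{\mathcal E}\,\nu_{N,z}([0,\eta])]\le C\eta^{2/5}$ for all $\eta>0$. Then the eigenvalue distribution of $Y_N$ converges to the Brown measure of $x$.*

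*Proof.* We have
$$S_{Y_N}(z,\varepsilon)-S_{Y_N}(z,0)=\int_0^\infty\nu_{N,z}([0,\eta])\frac{2\varepsilon\,d\eta}{\eta(\eta^2+\varepsilon)}.$$
The expectation of this quantity on $\mathcal E$ is $O(\varepsilon^{1/5})$, uniformly in $N$. So the logarithm is uniformly integrable in probability for $\nu_{N,z}$. Together with the convergence of $\nu_{N,z}$, this is the hypothesis of Girko's Hermitization lemma [4, Lemma 4.3], which gives the conclusion. ∎

### 2.2 Free Circular Brownian Motion

Let $c_t$ be $*$-free from $x_0$. The function $S(t,z,\varepsilon)=S_{x_0+c_t}(z,\varepsilon)$ solves (1.1). Put $p_0=\tau((|x_0-z|^2+\varepsilon_0)^{-1})$. The characteristic starting at $\varepsilon_0$ has lifetime $1/p_0$, and before that time
$$S\big(t,z,\varepsilon_0(1-tp_0)^2\big)=\tau\log(|x_0-z|^2+\varepsilon_0)-t\varepsilon_0p_0^2 .$$
Let $\gamma(z)$ be the infimum of those $\varepsilon_0>0$ whose lifetime exceeds $1$. Letting $\varepsilon_0\downarrow\gamma(z)$ gives
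$$S(1,z,0)=\tau\log(|x_0-z|^2+\gamma(z))-\gamma(z).\tag{2.1}$$
These facts are proved in [20, Section 3] for self-adjoint $x_0$. For general $x_0$, see Zhong [30] and Belinschi, Yin and Zhong [3].

Suppose $x_0$ is self-adjoint with law $\mu$, and define $\ell$ from $\mu$ as in Theorem 1.1. Then $\gamma(a+ib)=(\ell(a)^2-b^2)_+$. By [20, Theorem 3.13], the Brown measure of $x_0+c_1$ has density (1.2) on $\{|b|<\ell(a)\}$ and has no mass elsewhere. For $x_0=0$ it is uniform on the unit disk.

### 2.3 Superoperators

We write $\operatorname{tr}$ for the normalized trace. The symbols $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ denote the operator norm and the unnormalized Hilbert–Schmidt and trace norms. Superoperators act on $M_N(\mathbb C)$ with the inner product $\langle w,v\rangle=\operatorname{Tr}w^*v$, and $v\mapsto avb^*$ is identified with $a\otimes\bar b$. Constants $c,C>0$ may depend on $\sup_N\|H_N\|$, but never on $N$ or $r$. We always take $N$ large.

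Let $\Omega(v)=\operatorname{tr}(v)I$, and let $\Pi=1-\Omega$ be the orthogonal projection onto the traceless matrices. Define
$$\mathcal G(v)=\frac1{\sqrt r}\sum_jG_jvG_j^*,\qquad\mathcal G_0=\mathcal G-\mathbb E\mathcal G=\mathcal G-\sqrt r\,\Omega,$$
$$Q=\frac1r\sum_jG_j^*G_j,\qquad\tilde Q=\frac1r\sum_jG_jG_j^*.$$
The blocks $V_j=r^{-1/2}G_jQ^{-1/2}$ form a Haar isometry $V$ that is independent of $Q$. Hence both models have the form
$$X(v)=\mathcal G(AvA)+Dv+vD^*.\tag{2.2}$$

- For $X=\mathcal L+\sqrt r$, we take $A=I$ and $D=-iH-\frac12\sqrt r\,(Q-I)$.
- For $X=\sqrt r\,\Phi$, we take $A=Q^{-1/2}$ and $D=0$.

In both cases $\operatorname{Tr}X(v)=\sqrt r\operatorname{Tr}v$. So $X$ restricts to an operator $X^\circ$ on the traceless matrices. The eigenvalues of $X$ are those of $X^\circ$ together with $\sqrt r$.

### 2.4 Norm Estimates

The next proof adapts a comparison of Wick expansions used by Haagerup and Thorbjørnsen [18] and by Pisier [25].

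**Lemma 2.2.** *The following hold uniformly in $r\ge1$.*

1. *$\mathbb E\|\mathcal G_0\|\le C$ and $\mathbb P(\|\mathcal G_0\|>C)\le e^{-N}$.*
2. *For each fixed $p\ge1$, $\|\mathcal G_0^p\|\le10(p+2)^2$ with probability tending to one.*
3. *For each fixed $p\ge1$, $\|\Omega\mathcal G_0^p\Omega\|\to0$ in probability.*

*Proof.* Let $W$ be a word of length $m$ in a letter and its adjoint. Expand $\mathbb E\operatorname{Tr}W(\mathcal G_0)$ by Wick's formula. Each letter contains two Gaussian factors, and the centering removes exactly the pairings that join the two factors of some letter.

A remaining pairing links the letters into cycles of length at least two. The index $j$ is constant on each cycle, so the sum over these indices contributes $r^{\#\text{cycles}-m/2}\le1$. The sum over matrix indices contributes the same nonnegative weight as for the single operator $G_1\otimes\bar G_1$. Therefore
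$$\mathbb E\operatorname{Tr}W(\mathcal G_0)\le\mathbb E|\operatorname{Tr}W(G_1)|^2,\qquad\text{and so}\qquad\mathbb E\|\mathcal G_0^p\|^{2n}\le N^2\,\mathbb E\|G_1^p\|^{4n}.$$

For Point 1, take $p=1$ and $n=N$, and use $\mathbb E\|G_1\|^{4N}\le C^N$.

For Point 2, recall that $\|G_1^p\|\to\|c^p\|$ by [19] and that $\|c^p\|\le p+1$ by [17]. The function $\|G_1^p\|$ is Lipschitz on $\{\|G_1\|\le3\}$, so Gaussian concentration gives $\mathbb P(\|G_1^p\|>p+2)\le e^{-c_pN}$. With $n=\lceil\log N\rceil$ it follows that $\mathbb E\|G_1^p\|^{4n}\le2(p+2)^{4n}$. Markov's inequality gives the claim.

For Point 3, note that $\|\Omega\mathcal G_0^p\Omega\|=|\operatorname{tr}\mathcal G_0^p(I)|$. Compare its second moment in the same way with the expansion of $\mathbb E(\operatorname{tr}G_1^pG_1^{*p})^2$. Every pairing there has weight $O(N^{-2})$, except the one that is nested within each trace. That pairing is removed by the centering. ∎

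The standard bounds for extreme singular values of rectangular Gaussian matrices give $\mathbb E\|D\|\le C$. They also give
$$\|Q-I\|+\|\tilde Q-I\|\le Cr^{-1/2}$$
with probability at least $1-Ce^{-N}$. Let $\mathcal E_0$ be the event that this bound holds and $\|\mathcal G_0\|\le C$. For large $r$, on $\mathcal E_0$ we have
$$\tfrac12\le Q,\tilde Q\le2,\qquad\|D\|\le C,\qquad\|X^\circ\|\le C_1,\qquad\|X(I)-\sqrt r\,I\|\le C.\tag{2.3}$$
The third bound uses $\Pi\mathcal G=\Pi\mathcal G_0$. The fourth uses $\mathcal G(I)=\sqrt r\,\tilde Q$ and the bound $\|\mathcal G(A^2-I)\|\le\|A^2-I\|\,\|\mathcal G(I)\|$ for the positive map $\mathcal G$.

## 3 Small Singular Values

Fix $z\in\mathbb C$ and $\eta>0$. Let $P$ and $P'$ be the spectral projections of $|X^\circ-z|$ and $|(X^\circ-z)^*|$ for the interval $[0,\eta]$. They have the same rank, which we write as $uN^2$. The aim of this section is the following estimate.

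**Theorem 3.1.** *There are constants $r_0$ and $C$ with the following property. For any sequence $r=r_N\ge r_0$, there are events $\mathcal E\subset\mathcal E_0$ of probability tending to one such that*
$$\mathbb E[1_{\mathcal E}\,u]\le C\eta^{2/5}\qquad\text{for all }z\in\mathbb C,\ \eta>0.$$

By (2.3), we may assume $|z|\le C_1+1$. In Section 3.1 we bound from above a quantity $\Gamma$ that plays the role of the right side of (1.1). We then bound $\Gamma$ from below by a power of $u$. For this we regard singular vectors as $N\times N$ matrices and separate two regimes according to their approximate rank.

### 3.1 The Hamilton–Jacobi Inequality

If a fraction $u$ of the singular values lies below $\sqrt\varepsilon$, the right side of (1.1) is at least $u^2/(4\varepsilon)$. Our operators are not holomorphic in the noise, and the Itô term of the log determinant has no definite sign. We recover positivity by averaging over $\varepsilon$:
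$$f(x):=\sqrt{x^2+\eta^2}=\eta+\frac1{2\pi}\int_{\eta^2}^\infty\log\Big(1+\frac{x^2}\varepsilon\Big)\frac{d\varepsilon}{\sqrt{\varepsilon-\eta^2}}.$$
The function $f$ is convex, $|f'|\le1$, and $f''\ge1/(3\eta)$ on $[-\eta,\eta]$.

The noise is Brownian motion on $U(rN)$, acting on $V$ from the left while $Q$ stays fixed. Let $\Xi$ run over a basis of $\mathfrak u(rN)$ that is orthonormal for $rN\operatorname{Tr}(\Xi^*\Xi')$. Let $\partial_\Xi$ be the derivative along $e^{t\Xi}V$, and put $\Delta_V=\sum_\Xi\partial_\Xi^2$. For every $rN\times rN$ matrix $M$,
$$\sum_\Xi\Xi M\Xi=-\operatorname{tr}(M)I,\qquad\sum_\Xi|\operatorname{Tr}\Xi M|^2=\frac{\|M\|_2^2}{rN}.\tag{3.1}$$
Define
$$\Gamma=\sum_\Xi\|P'(\partial_\Xi X^\circ)P\|_2^2.$$
The following argument is related to the regularity proofs of Charlesworth and Shlyakhtenko [10] and Banna and Mai [2] for free variables.

**Lemma 3.2.** *We have $\mathbb E[1_{\mathcal E_0}\Gamma]\le CN^2\eta$.*

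*Proof.* Condition on a value of $Q$ with $\frac12\le Q\le2$. Then $X^\circ$ is an affine function of matrices of the form $VBV^*$, with $B$ fixed. By (3.1), $\Delta_V(VBV^*)=-2(VBV^*-\mathbb E\,VBV^*)$. Hence
$$\Delta_VX^\circ=-2\big(X^\circ-\mathbb E[X^\circ\mid Q]\big).\tag{3.2}$$
Let
$$K=\begin{pmatrix}0&X^\circ-z\\(X^\circ-z)^*&0\end{pmatrix},$$
with eigenvalues $\kappa_i$ and orthonormal eigenvectors $e_i$. Then
$$\Delta_V\operatorname{Tr}f(K)=\operatorname{Tr}\big(f'(K)\Delta_VK\big)+\sum_\Xi\sum_{i,j}\frac{f'(\kappa_i)-f'(\kappa_j)}{\kappa_i-\kappa_j}\,|\langle e_i,(\partial_\Xi K)e_j\rangle|^2,$$
where the quotient means $f''(\kappa_i)$ if $\kappa_i=\kappa_j$.

Every term of the last sum is nonnegative. The spectral projection of $K$ for $[-\eta,\eta]$ is $P'\oplus P$, so the sum is at least $2\Gamma/(3\eta)$. The left side has mean zero because $V$ is Haar distributed. Therefore
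$$\mathbb E[\Gamma\mid Q]\le C\eta N^2\,\mathbb E[\|X^\circ\|\mid Q].$$
For these $Q$ we have $\|X^\circ\|\le2\|\mathcal G_0\|+2\|D\|$, which has bounded expectation. Integrating over $Q$ finishes the proof. ∎

### 3.2 Two Regimes

Let $\sigma_1(v)\ge\dots\ge\sigma_N(v)$ be the singular values of $v\in M_N(\mathbb C)$. Put
$$T_j(v)=\Big(\sum_{i\ge j}\sigma_i(v)^2\Big)^{1/2},\qquad q(v)=\max_{1\le j\le N}\Big(\frac jN\Big)^{1/8}T_j(v).$$
Thus $T_j(v)$ is the Hilbert–Schmidt distance from $v$ to the matrices of rank less than $j$. For $v\neq0$, let $k(v)$ be the smallest index attaining the maximum.

The two regimes are $k(v)\le\alpha N$ and $k(v)>\alpha N$, for a small constant $\alpha$. This is a matrix version of the division into compressible and incompressible vectors used by Rudelson and Vershynin [26].

We have $T_j(avb)\le\|a\|\|b\|T_j(v)$ and $T_{2j-1}(v+v')\le T_j(v)+T_j(v')$. Together with the definition, these give
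$$\begin{gathered}q(avb)\le\|a\|\|b\|q(v),\qquad q(v+v')\le2\big(q(v)+q(v')\big),\\ q(v)\le T_{k(v)}(v),\qquad\|v\|_2\le N^{1/8}q(v).\end{gathered}\tag{3.3}$$
The Cauchy–Schwarz inequality on dyadic blocks of indices gives, for real $J>0$,
$$\sum_{i\le J}\sigma_i(v)\le\sum_{2^l\le J}2^{l/2}T_{2^l}(v)\le C(J/N)^{3/8}\sqrt N\,q(v).\tag{3.4}$$

#### 3.2.1 Low rank

We show that matrices in the first regime are not approximate null vectors.

**Lemma 3.3.** *For $J\ge1$, the set $\{v:q(v)\le(J/N)^{1/8}\}$ can be covered by $e^{CJN}$ Hilbert–Schmidt balls of radius $3$.*

*Proof.* Split the singular value decomposition as $v=\sum_{l\ge0}v_l$, where $v_l$ contains the indices in $[2^l,2^{l+1})$. Then $v_l$ has rank at most $2^l$ and $\|v_l\|_2\le(J/2^l)^{1/8}$. The sum of the terms with $2^l>J$ has norm at most $1$.

For $\delta\le R$, the matrices of rank at most $m$ and norm at most $R$ have a $\delta$-net of size $(CR/\delta)^{CmN}$. This follows by discretizing the factors of the singular value decomposition, as in [9, Lemma 3.1]. For $2^l\le J$, approximate $v_l$ within $2^l/J$. These errors add up to at most $2$. The logarithm of the number of choices is at most
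$$CN\sum_{2^l\le J}2^l\big(1+\log(J/2^l)\big)\le CJN.\qquad∎$$

**Lemma 3.4.** *There is an absolute constant $c_0\in(0,1)$ such that, for deterministic $v,y$ and $1\le k\le N$ with $T_k(v)>0$,*
$$\mathbb P\big(\|\Pi(\mathcal Gv+y)\|_2\le c_0T_k(v)\big)\le2\exp\big(-c_0N\min(rk,N)\big).$$

*Proof.* Normalize $T_k(v)=1$. Put $m=\min(rk,N)$ and $n=\lfloor N/2\rfloor$. Let $Z$ and $y'$ be the upper right $n\times n$ corners of $\mathcal Gv$ and $y$. These corners contain no diagonal entry, so $\|\Pi(\mathcal Gv+y)\|_2\ge\|Z+y'\|_2$.

The first $n$ rows of $G_j$ are independent of the last $n$ rows. By the singular value decomposition of $v$,
$$Z=\sum_{a=1}^{rN}\beta_a\,g_a'g_a^*.$$
Here the $g_a,g_a'\in\mathbb C^n$ are independent Gaussian vectors with covariance $I/N$. The numbers $\beta_a$ are the $\sigma_i(v)/\sqrt r$, each repeated $r$ times.

Given the $g_a$, the rows of $Z$ are independent centered Gaussian vectors. The shift by $y'$ can only decrease the following Gaussian integral, so
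$$\mathbb E\,e^{-Nm\|Z+y'\|_2^2}\le\mathbb E\det\Big(I+\sum_ax_ag_ag_a^*\Big)^{-n},\qquad x_a=\min(m\beta_a^2,1).\tag{3.5}$$
We claim that $\sum_ax_a\ge m$. If $m\sigma_k(v)^2\ge r$, then at least $rk\ge m$ of the $x_a$ equal $1$. Otherwise the indices $i\ge k$ are not truncated, and they contribute $mT_k(v)^2=m$.

Let $M_a=I+\sum_{b\le a}x_bg_bg_b^*$, so that
$$\det M_a=(1+x_ag_a^*M_{a-1}^{-1}g_a)\det M_{a-1}.$$
Let $\chi_a$ be the squared norm of the projection of $g_a$ onto the span of the $\lceil n/2\rceil$ lowest eigenvectors of $M_{a-1}$, chosen measurably. The variables $N\chi_a$ are i.i.d. with law $\mathrm{Gamma}(\lceil n/2\rceil)$. In particular,
$$\mathbb E(1+\chi_a/2)^{-n}\le\mathbb P(\chi_a\le1/20)+(41/40)^{-n}\le e^{-cN}.$$

Suppose $\det M_{rN}\le2^{n/2}$. Then every $M_{a-1}$ has at least $\lceil n/2\rceil$ eigenvalues in $[1,2]$, and hence
$$\det M_{rN}\ge\prod_a(1+x_a\chi_a/2)\ge\prod_a(1+\chi_a/2)^{x_a}.$$
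Since $x_a\le1$, independence and Jensen's inequality bound (3.5) by
$$2^{-n^2/2}+\prod_ae^{-cNx_a}\le2e^{-c'Nm}.$$
Markov's inequality now gives $\mathbb P(\|Z+y'\|_2^2\le c'/2)\le2e^{-c'Nm/2}$. ∎

**Proposition 3.5.** *For each $L\ge1$ there is $\alpha\in(0,1)$ such that, for $r\ge1/\alpha$, the following holds with probability at least $1-Ce^{-N}$. Whenever $1\le k\le\alpha N$ and*
$$q(v),\,q(y)\le L(k/N)^{1/8}T_k(v),$$
*both $\|\Pi(\mathcal Gv+y)\|_2$ and $\|\Pi(\mathcal G^*v+y)\|_2$ are at least $c_0T_k(v)/4$.*

*Proof.* The operators $\mathcal G$ and $\mathcal G^*$ have the same law, so we treat $\mathcal G$. We may assume $T_k(v)=1$ and, by Lemma 2.2, $\|\Pi\mathcal G\|\le C$. Choose $\theta>0$ with $3\theta(C+1)\le c_0/4$.

Apply Lemma 3.3 to $v/\theta$ and $y/\theta$ with $J=k(L/\theta)^8$. This gives a deterministic set of at most $e^{C_LkN}$ pairs that contains a pair $(v',y')$ within $3\theta$ of $(v,y)$ in each coordinate. Since $T_k$ is $1$-Lipschitz, $T_k(v')\ge\frac12$.

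By Lemma 3.4, all pairs in this set with $T_k(v')\ge\frac12$ satisfy $\|\Pi(\mathcal Gv'+y')\|_2\ge c_0/2$, except with probability
$$2\exp\big(C_LkN-c_0N\min(rk,N)\big).$$
If $\alpha\le c_0/(C_L+1)$, this probability is at most $2e^{-kN}$. Passing from $(v',y')$ to $(v,y)$ costs at most $c_0/4$. It remains to sum over $k$. ∎

**Corollary 3.6.** *There are $\alpha,c>0$ and, for all large $r$, an event $\mathcal E\subset\mathcal E_0$ of probability at least $1-Ce^{-N}$ on which the following holds. For $|z|\le C_1+1$ and every nonzero traceless $v$ with $k(v)\le\alpha N$,*
$$\|(X^\circ-z)v\|_2\ge c\,q(v),\qquad\|(X^\circ-z)^*v\|_2\ge c\,q(v).$$

*Proof.* Let $\mathcal E$ be the intersection of $\mathcal E_0$ with the event of Proposition 3.5, for a large constant $L$. Write $k=k(v)$, so that $q(v)=(k/N)^{1/8}T_k(v)$.

By (2.2),
$$(X^\circ-z)v=\Pi\big(\mathcal G(AvA)+y\big),\qquad y=(D-z)v+vD^*.$$
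By (2.3) and (3.3), both $q(AvA)$ and $q(y)$ are at most $Cq(v)$, and $T_k(AvA)\ge T_k(v)/2$. So the proposition applies and gives the first bound.

For the adjoint, write
$$(X-z)^*v=A(\mathcal G^*v+y)A,\qquad y=A^{-1}\big((D^*-\bar z)v+vD\big)A^{-1}.$$
Again $q(y)\le Cq(v)$, so $\|(X-z)^*v\|_2\ge c_0T_k(v)/8$. We must still apply $\Pi$, because $(X^\circ-z)^*v=\Pi(X-z)^*v$. Since $v$ is traceless, (2.3) and (3.4) give
$$\|\Omega(X-z)^*v\|_2=\frac{|\langle X(I)-\sqrt r\,I,v\rangle|}{\sqrt N}\le\frac{C\|v\|_1}{\sqrt N}\le Cq(v)\le C\alpha^{1/8}T_k(v).$$
After decreasing $\alpha$, this is at most $c_0T_k(v)/16$. The second bound follows because $T_k(v)\ge q(v)$. ∎

#### 3.2.2 High rank

The constant $\alpha$ is now fixed. We show that in the second regime the matrix elements of $X$ respond to the noise.

**Lemma 3.7.** *If $r$ is large enough, the following holds on $\mathcal E_0$. For all nonzero traceless $v,w$ with $k(v),k(w)>\alpha N$,*
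$$\sum_\Xi|\langle w,(\partial_\Xi X)v\rangle|^2\ge\frac{q(v)^2q(w)^2}{16N^2}.$$

*Proof.* Put $B=Q^{1/2}AvAQ^{1/2}$. The part of $\langle w,Xv\rangle$ that depends on $V$ is $\sqrt r\operatorname{Tr}((I\otimes w^*)VBV^*)$. By (3.1),
$$\sum_\Xi|\langle w,(\partial_\Xi X)v\rangle|^2=\frac1N\big\|[VBV^*,I\otimes w^*]\big\|_2^2.$$
Multiply the commutator by $I-VV^*$ on the left and by $V$ on the right. With $\Psi(y)=V^*(I\otimes y)V$, we obtain
$$\sum_\Xi|\langle w,(\partial_\Xi X)v\rangle|^2\ge\frac1N\operatorname{Tr}(B^*EB),\qquad E=\Psi(ww^*)-\Psi(w)\Psi(w)^*\ge0.\tag{3.6}$$

The map $\Psi(y)=r^{-1/2}Q^{-1/2}\mathcal G^*(y)Q^{-1/2}$ is unital and completely positive. The operators $\mathcal G^*$ and $\mathcal G_0^*$ agree on traceless matrices, and $\Psi^*(I)\le2\tilde Q\le4$. Hence
$$\|\Psi(y)-\operatorname{tr}(y)I\|_2\le Cr^{-1/2}\|y\|_2,\qquad\|\Psi(y)\|_1\le4\|y\|_1.\tag{3.7}$$

*The first term of $E$.* Let $k=k(w)$, let $y=\min(ww^*,\sigma_k(w)^2)$, and let $m=\operatorname{Tr}y$. Then $m\ge T_k(w)^2\ge q(w)^2$ and $m\ge k\sigma_k(w)^2$. Thus $\|y\|_2^2\le m^2/(\alpha N)$. By (3.7), at most $CN/(\alpha r)$ eigenvalues of $\Psi(y)$ lie below $m/(2N)$. Since $\Psi(ww^*)\ge\Psi(y)$, at most that many eigenvalues of $\Psi(ww^*)$ lie below $q(w)^2/(2N)$.

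*The second term of $E$.* Split $w=w'+w''$, where $w'$ contains the singular values with index less than $N/r$. By (3.4) and the definition of $q$,
$$\|w'\|_1\le Cr^{-3/8}\sqrt N\,q(w),\qquad\|w''\|_2\le r^{1/8}q(w).$$
Since $w$ is traceless, $|\operatorname{Tr}w''|\le\|w'\|_1$. So (3.7) gives
$$\|\Psi(w)\|_1\le5\|w'\|_1+C\sqrt{N/r}\,\|w''\|_2\le Cr^{-3/8}\sqrt N\,q(w).$$
Thus at most $Cr^{-3/8}N$ eigenvalues of $\Psi(w)\Psi(w)^*$ exceed $q(w)^2/(4N)$.

For large $r$, the two exceptional counts add up to at most $\alpha N$. By the min-max principle, at most $\alpha N$ eigenvalues of $E$ lie below $q(w)^2/(4N)$. Since $k(v)>\alpha N$,
$$\operatorname{Tr}(B^*EB)\ge\frac{q(w)^2}{4N}\,T_{k(v)}(B)^2.$$
Finally, $T_{k(v)}(B)\ge T_{k(v)}(v)/2\ge q(v)/2$. Substituting in (3.6) proves the lemma. ∎

### 3.3 Proof of Theorem 3.1

Fix an outcome in $\mathcal E$ with $u>0$. Let $g,g'$ be auxiliary independent $N\times N$ matrices with standard complex Gaussian entries. Extend $P$ and $P'$ by zero on the scalar matrices, and put $v=Pg$ and $w=P'g'$. Then
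$$\Gamma=\mathbb E_{g,g'}\sum_\Xi|\langle w,(\partial_\Xi X)v\rangle|^2.\tag{3.8}$$

The variable $\|v\|_2^2$ has law $\mathrm{Gamma}(uN^2)$, so it is at least $uN^2/2$ with probability at least $\frac12$. The matrix $g-v$ is centered and independent of $v$, so $\mathbb E_g\|v\|\le\mathbb E_g\|g\|\le3\sqrt N$. Hence, with probability at least $\frac14$,
$$\|v\|_2^2\ge uN^2/2\qquad\text{and}\qquad\|v\|\le12\sqrt N.$$
In that case $\|v\|^2\le288\|v\|_2^2/(uN)$. Taking $j=\lceil uN/576\rceil$ gives $T_j(v)^2\ge\|v\|_2^2/2$. Therefore
$$q(v)\ge cu^{1/8}\|v\|_2\qquad\text{and}\qquad q(v)^2\ge cu^{5/4}N^2.\tag{3.9}$$
With probability at least $\frac1{16}$, both $v$ and $w$ satisfy (3.9).

By the definition of $P$ and $P'$,
$$\|(X^\circ-z)v\|_2\le\eta\|v\|_2,\qquad\|(X^\circ-z)^*w\|_2\le\eta\|w\|_2.$$
Suppose $\eta<c_2u^{1/8}$ for a small constant $c_2$. Then (3.9) and Corollary 3.6 force $k(v),k(w)>\alpha N$. Lemma 3.7 and (3.8) give $\Gamma\ge cu^{5/2}N^2$.

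If instead $\eta\ge c_2u^{1/8}$, then $u^{5/2}\le u^{1/8}\le\eta/c_2$. In either case,
$$u^{5/2}\le C\eta+C\Gamma/N^2\qquad\text{on }\mathcal E.$$
By Lemma 3.2, $\mathbb E[1_{\mathcal E}u^{5/2}]\le C\eta$. Jensen's inequality completes the proof. ∎

## 4 The Limit Laws

### 4.1 The Free Limit

Put $R=\sqrt r\,(Q-I)=r^{-1/2}\sum_jR_j$, where $R_j=G_j^*G_j-I$. Let $\mathscr B$ be the von Neumann algebra generated by $h$ and $s$, and let $\bar{\mathscr B}$ be its conjugate algebra. The next proof is the usual moment argument for noncommutative central limit theorems; compare [24, Lecture 8] and [22].

**Proposition 4.1.** *If $r=r_N\to\infty$, then*
$$(\mathcal G_0,\ R\otimes I,\ I\otimes\bar R,\ H\otimes I,\ I\otimes\bar H)\longrightarrow(c,\ s\otimes1,\ 1\otimes\bar s,\ h\otimes1,\ 1\otimes\bar h)$$
*in $*$-moments, in probability. Here $c$ is a standard circular element $*$-free from $\mathscr B\otimes\bar{\mathscr B}$.*

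*Proof.* Take a word $W$ with $m$ random letters. Each random letter is $r^{-1/2}$ times a sum over $j$ of centered terms. Group the terms of $W$ by the partition $\pi$ of the random letters according to equal values of $j$. This gives
$$\mathbb E\operatorname{tr}W=\sum_\pi\frac{r(r-1)\cdots(r-|\pi|+1)}{r^{m/2}}\,a_N(\pi).$$
The number $a_N(\pi)$ does not depend on $r$, and it vanishes if $\pi$ has a singleton.

Since $\Omega$ has rank one, replacing $G_j\otimes\bar G_j-\Omega$ by $G_j\otimes\bar G_j$ changes $a_N(\pi)$ by $o(1)$. The normalized trace then factors into two normalized traces of $N\times N$ words. By Voiculescu's asymptotic freeness theorem [24, Lecture 22] and Gaussian concentration, each factor converges in every $L^p$. The limit is obtained by replacing $G_j$ and $H$ with free circular elements $g_j$ and a free copy of $h$. In particular $a_N(\pi)$ is bounded, and only pairings survive as $r\to\infty$.

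Call the random letters of type $\mathcal G_0$ (including $\mathcal G_0^*$), type $R\otimes I$ and type $I\otimes\bar R$. A pair of letters of different types leaves a single centered free variable in one tensor factor, so it contributes zero.

In the remaining terms each $g_j^*g_j-1$ occurs exactly twice, in the same factor. It has mean $0$ and variance $1$. By the free Wick formula, summing over the pairings of these letters replaces $R$ by $s$ in each factor.

We are left with a sum over pairings $\pi$ of the letters $\mathcal G_0,\mathcal G_0^*$, separated by elements $b_i\otimes\bar b_i'$ of $\mathscr B\otimes\bar{\mathscr B}$. By [24, Theorem 14.4], each factor vanishes unless $\pi$ is non-crossing and joins every $\mathcal G_0$ to a $\mathcal G_0^*$. In that case the product of the two factors is
$$\prod_F(\tau\otimes\tau)\Big(\prod_{i\in F}b_i\otimes\bar b_i'\Big),$$
where $F$ runs over the blocks of the Kreweras complement of $\pi$. By the same theorem, the sum of these terms is the corresponding moment of a circular element $*$-free from $\mathscr B\otimes\bar{\mathscr B}$.

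The same expansion applies to $\mathbb E|\operatorname{tr}W|^2$. A pair that links the two traces leaves a singleton in each, so its contribution tends to zero. Hence the variance of $\operatorname{tr}W$ tends to zero. ∎

### 4.2 The Lemon Law

*Proof of Points 1 and 2 of Theorem 1.1.* The operator $X^\circ$ is the compression of $\mathcal G_0+D\otimes I+I\otimes\bar D$ to a subspace of codimension one. By Proposition 4.1 and interlacing, the singular value distribution of $X^\circ-z$ converges to the law of $|x_0+c-z|$. Theorem 3.1 and Lemma 2.1 give Point 1. The logarithmic potential of the limit is given by (2.1).

If $H=0$, then $x_0=-\frac12(s\otimes1+1\otimes\bar s)$ is self-adjoint with law $\mu$. Section 2.2 gives the density (1.2) on $\{|b|<\ell(a)\}$.

It remains to see that $\ell(a)>0$ exactly when $|a|<2$. For $|a|<2$, the density of $\mu$ is positive and continuous near $a$, so $\int(a-x)^{-2}d\mu(x)=\infty$. For $a\ge2$, let $s_1,s_2$ be independent standard semicircular variables. The arithmetic-geometric mean inequality gives
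$$\int\frac{d\mu(x)}{(a-x)^2}\le\mathbb E\frac1{(2-s_1)(2-s_2)}=1.$$
Thus $\ell(a)=0$. The case $a\le-2$ is symmetric. ∎

Let $G_\mu$ be the Cauchy transform of $\mu$. The nonreal boundary points of the lemon are the nonreal solutions of $\operatorname{Im}(z+G_\mu(z))=0$. This is the curve predicted in [13].

### 4.3 The Circular Law and the Second Eigenvalue

*Proof of Points 1 and 2 of Theorem 1.2.* On $\mathcal E_0$ we have $\|A-I\|\le Cr^{-1/2}$. So $X^\circ$ differs from the restriction of $\Pi\mathcal G_0$ by $O(r^{-1/2})$ in norm. By Proposition 4.1, the singular value distribution of $X^\circ-z$ converges to the law of $|c-z|$. Theorem 3.1 and Lemma 2.1 give Point 1.

The number $\sqrt r\,|\lambda_2|$ is the spectral radius of $X^\circ$. By Point 1, it is at least $1-o(1)$ in probability.

For the upper bound, fix $p$ and expand $(\Pi\mathcal G_0)^p$ using $\Pi=1-\Omega$. The terms containing $\Omega$ at least twice tend to zero by Point 3 of Lemma 2.2. The other terms are $\mathcal G_0^p$ and $-\mathcal G_0^i\Omega\mathcal G_0^{p-i}$ for $0\le i<p$. By Point 2 of the same lemma,
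$$\|(X^\circ)^p\|\le100(p+2)^5$$
with probability tending to one. The spectral radius is at most the $p$-th root of this bound, and that root tends to $1$ as $p\to\infty$. ∎

### 4.4 A Fixed Number of Operators

*Proof of Point 4 of Theorem 1.1 and Point 3 of Theorem 1.2.* Fix $r\ge r_0$. Let $g_1,\dots,g_r$ be free standard circular elements, free from $h$. Let $\mathsf a$ and $\mathsf d$ be obtained from $A$ and $D$ by substituting $g_j$ for $G_j$ and $h$ for $H$. On $\mathcal E_0$, the matrix $A$ is uniformly approximated by polynomials in $Q$. Asymptotic freeness in each tensor factor therefore shows that $X$ converges in $*$-moments, in probability, to
$$x=\frac1{\sqrt r}\sum_{j=1}^rg_j\mathsf a\otimes\overline{g_j\mathsf a}+\mathsf d\otimes1+1\otimes\bar{\mathsf d}.$$
By interlacing, the singular value distribution of $X^\circ-z$ converges to the law of $|x-z|$. Theorem 3.1 and Lemma 2.1 finish the proof. ∎

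## Appendix A. Traceless Jump Operators

Here we prove Point 3 of Theorem 1.1. Let $r=N^2-1$, $H=0$ and $a_j=\operatorname{tr}G_j$. Expanding $G_j=G_j^\circ+a_jI$ gives
$$\mathcal D[G_j](v)=\mathcal D[G_j^\circ](v)+\tfrac12[\bar a_jG_j-a_jG_j^*,v].$$
Hence $X=r^{-1/2}\sum_j\mathcal D[G_j^\circ]+\sqrt r$ has the form (2.2) with $A=I$ and
$$D=-\tfrac12R+D',\qquad D'=-\frac1{2\sqrt r}\sum_j(\bar a_jG_j-a_jG_j^*).$$
The matrix $D'$ is unchanged if $G_j$ is replaced by $G_j^\circ$. The $a_j$ have variance $N^{-2}$ and are independent of the $G_j^\circ$. Conditioning on the $a_j$ gives $\mathbb E\|D'\|\le C/N$. So $D'$ does not affect the limiting singular value distributions.

We add to $\mathcal E_0$ the conditions $\|D'\|\le1$ and
$$\frac1r\sum_j|\operatorname{Tr}G_jM|^2\le\frac CN\|M\|_2^2\qquad\text{for all }M\in M_N(\mathbb C).\tag{A.1}$$
The second condition bounds the norm of an $r\times N^2$ Gaussian matrix. Both conditions hold with probability tending to one.

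The proof of Corollary 3.6 uses only a bound on $\|D\|$, so it is unchanged. Given $Q$, the matrix $D'$ is linear in matrices of the form $VBV^*$. So (3.2) and Lemma 3.2 also remain valid.

In Lemma 3.7, the matrix element $\langle w,Xv\rangle$ has the additional term $\operatorname{Tr}(D'M)$, where $M=[v,w^*]$. By (3.1) and $Q\le2$, for any matrices $Y_j$,
$$\sum_\Xi\Big|\sum_j\operatorname{Tr}(Y_j\,\partial_\Xi G_j)\Big|^2\le\frac2N\sum_j\|Y_j\|_2^2.$$
Apply this bound, or its complex conjugate, to the four terms of $\partial_\Xi\operatorname{Tr}(D'M)$. We get
$$\sum_\Xi|\partial_\Xi\operatorname{Tr}(D'M)|^2\le\frac C{rN}\sum_j\Big(|a_j|^2\|M\|_2^2+\frac{|\operatorname{Tr}G_jM|^2+|\operatorname{Tr}G_jM^*|^2}N\Big)\le\frac{C\|M\|_2^2}{N^3}.$$
The last step uses (A.1) for $M$, $M^*$ and $I/N$. By (3.3), $\|M\|_2^2\le4\sqrt N\,q(v)^2q(w)^2$. So the additional term contributes $O(N^{-5/2})\,q(v)^2q(w)^2$. By the triangle inequality in $\ell^2$, Lemma 3.7 holds for large $N$ with $32$ in place of $16$.

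Theorem 3.1 therefore holds for this $X$. As in Section 4.2, its eigenvalue distribution converges to the lemon law.

Finally, put $\kappa=Nr/\sum_j\|G_j^\circ\|_2^2$. Since $N\sum_j\|G_j^\circ\|_2^2$ has law $\mathrm{Gamma}(r^2)$, we have $\kappa=1+O(N^{-2})$ in probability. Then
$$N(\mathcal L_W+1)=\frac{N\kappa}{\sqrt r}\,X+N(1-\kappa).$$
The two scalar coefficients tend to $1$ and $0$, which proves Point 3. ∎
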